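\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\renewcommand\O{\mathcal O}
\newcommand\PP{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cR{\mathcal R}
\newcommand\Sev{\operatorname{Sev}}
\newcommand\GW{\operatorname{GW}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}

\title{Counting curves of every genus and class on $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every projective $K3$ surface, every curve class $\beta$ and every genus $g$ we give an explicit number $N_g(\beta)$, depending only on the Picard lattice, which bounds the number of integral genus $g$ curves in $|\beta|$ through $g$ general points. No ampleness or primitivity is assumed.

The bound is attained for all $g$ and $\beta$ if and only if the rational curves on the surface have normal crossings. On every $K3$ surface it is attained after an arbitrarily small exact perturbation of the holomorphic 2-form.

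The proof combines a transversality theorem for holomorphic symplectic surfaces with a formula, in Schur functions, for the contribution of any thickened nodal curve to reduced Gromov--Witten theory.
\end{abstract}
\maketitle

\section{Introduction}
Let $S$ be a complex projective $K3$ surface with holomorphic symplectic form $\Omega$, and let $\beta\ne0$ be an effective class. Integral curves of geometric genus $g$ in $|\beta|$ move in $g$-dimensional families. The number passing through $g$ general points is the \emph{Severi degree} $\Sev_g(\beta)$.

When $\beta$ is sufficiently ample compared with the number of nodes, $\Sev_g(\beta)$ is given by G\"ottsche's universal polynomial \cite{G, KST}. When $\beta$ is the primitive class of a general $K3$ surface, it is given by the formulae of Yau--Zaslow and Bryan--Leung \cite{YZ, Be, BL, C2}. For arbitrary $\beta$ one knows instead the reduced Gromov--Witten invariant with $g$ point insertions:
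\begin{equation}\label{GW}
\GW_g(\beta)=\sum_{k|\beta}k^{4g-3}\,n_g\Big(\frac{\beta^2}{2k^2}\Big),\qquad
\sum_mn_g(m)z^m=\frac{\big(\sum_{n\ge1}n\sigma(n)z^n\big)^g}{z\prod_{n\ge1}(1-z^n)^{24}}\,,
\end{equation}
where $\sigma(n)$ is the sum of the divisors of $n$. This is \cite{BL} for primitive classes and \cite{KMPS} for $g=0$. The general case is the multiple cover formula of Oberdieck and Pandharipande \cite[Theorem 3]{OP}, which is unconditional for these insertions.

But \eqref{GW} also counts maps onto reducible and nonreduced curves, so it does not answer the classical question. The degenerate contributions have been analysed in divisibility two and low genus \cite{Ga, Wu, LL}; see \cite[Section 4]{De} for a survey.

The simplest case shows what is involved. Let $S$ be the double plane branched over a general sextic, and $L$ the pullback of a line. There are $324$ rational curves in $|L|$, each with two nodes, and $30$ curves of genus one through a general point $p$. A genus one map through $p$ in the class $2L$ is of one of three kinds. It is birational onto an integral curve, or it is one of the three double covers of one of the $30$ curves, or it is one of the $30$ glued to one of the $324$ at one of their two common points. Hence
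$$
49500=\GW_1(2L)=\Sev_1(2L)+3\cdot30+2\cdot30\cdot324,
$$
and $\Sev_1(2L)=29970$.

Two things obstruct this argument in general. Trees of multiple covers form singular moduli spaces of arbitrarily large dimension, and the rational curves on $S$ need not be in general position. We deal with the first by degenerating $S$ to the normal cone of a nodal curve, which gives a closed formula for all contributions (Theorem \ref{local}). We deal with the second by deforming a neighbourhood of the curves, keeping the periods of $\Omega$ fixed (Theorem \ref{generic}).

The outcome is a recursion \eqref{rec} for numbers $N_g(\beta)$. Theorem \ref{main} says that $\Sev_g(\beta)\le N_g(\beta)$ on every $K3$ surface, and that $N_g(\beta)$ is the exact count after a small perturbation of $\Omega$. It also says that equality holds on $S$ itself, for all $g$ and $\beta$, exactly when every finite union of rational curves on $S$ is nodal. Nothing need be assumed about the curves of positive genus.

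We do not prove that the very general $K3$ surface has this last property. That would strengthen Chen's conjecture that its rational curves are nodal \cite{C1}, which he proved in the primitive class \cite{C2}. So on that surface our exact formula for all classes remains conditional.

\subsection*{Motivation} In \cite{KST} ampleness is used to make the curves in a linear system as generic as possible, and the count is then extracted from local contributions. Without ampleness we get genericity by moving the surface. Deforming a complex manifold near its curves by regluing is an idea of Pardon \cite{Pa}, who used it for threefolds. Here the periods must be preserved, so reducible curves survive and their contributions have to be computed. The formula for them has the shape of the topological vertex \cite{AKMV, LLLZ} and rests on \cite{BP}. Maulik's theorem \cite{Ma} is an analogue for stable pairs.

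\subsection*{Notation} Genus means geometric genus, except for domains of stable maps. Rational curves are integral. A nodal curve is a reduced curve with at worst ordinary double points. We fix an integral K\"ahler form $\omega$ on $S$ and use it to measure degrees. The transpose of a partition $\lambda$ is $\lambda'$. We write $s_\lambda(p)$ for the Schur function as a polynomial in the power sums $p_n$. Without an argument, $s_\lambda$ and $s_{\lambda/\eta}$ are evaluated at $(q^{1/2},q^{3/2},\ldots)$ with $q=e^{-u}$, that is at $p_n=1/(2\sinh(nu/2))$.

\section{Curves through general points}\label{curves}
Fix $g\ge0$, general points $p_1,\ldots,p_g\in S$, and a degree bound $D$. We will work on holomorphic symplectic surfaces $(U,\Omega)$ which, as smooth manifolds, are open subsets of $S$, and whose complex structures are tamed by $\omega$.

Let $A\subset\{1,\ldots,g\}$, possibly empty, and write $p_A=\{p_i\}_{i\in A}$. An \emph{$A$-curve} is a compact integral curve through $p_A$ of genus $\le|A|$ and degree $\le D$. An \emph{$A$-map} is a nonconstant stable map of genus $|A|$ and degree $\le D$, with markings indexed by $A$, sending the $i$th marking to $p_i$. It is \emph{simple} if it is the normalisation of its image. All our surfaces will satisfy
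\begin{equation}\label{F}
\text{for each $A$ there are finitely many $A$-curves, all of genus $|A|$.}
\end{equation}
An $A$-curve then contains no other $p_i$, so it determines its \emph{label} $A$.

Condition \eqref{F} controls the shape of an $A$-map. Each curve in the image has genus at least the number of points of $p_A$ on it, and these genera add up to at most $|A|$. So equality holds throughout, and we find the following.
\begin{itemize}
\item The image consists of rational curves and of curves whose labels partition $A$.
\item The dual graph of the domain is a tree.
\item Each image curve of positive genus is dominated by exactly one component. This is its normalisation or, in genus one, an \'etale cover of it. All other components are rational.
\end{itemize}
By stability, an $A$-map whose cycle is an integral curve is simple. So the curves in the image of a nonsimple $A$-map have smaller degree than the map.

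If the normalisation $f\colon\bar C\to U$ of a curve is an immersion, $\Omega$ identifies its normal bundle $N_f$ with $K_{\bar C}$. Call an $A$-curve \emph{regular} if it is immersed, is smooth at $p_A$, and has $H^0(K_{\bar C}(-p_A))=0$. Call an $A$-map $f$ \emph{tame} if the curves in its image are regular and, for every connected component $\Phi$ of a fibre of $f$, the germ of $f$ along $\Phi$ maps onto either one smooth branch or two transverse ones.

\begin{prop}\label{onS}
The surface $S$ satisfies \eqref{F}, and its $A$-curves are regular for $A\ne\emptyset$. If the rational components of each nonintegral member of $|\beta|$ form a nodal curve, then every nonsimple $A$-map in the class $\beta$ is tame.
\end{prop}

\begin{proof}
We use standard facts on equigeneric families, for which see \cite{DS}. At a general point of a reduced family of integral curves of genus $h$, the tangent space injects into $H^0(N_f/\text{torsion})=H^0(K_{\bar C}(-\mathrm{Ram}\,f))$. So the family has dimension $\le h$, which gives \eqref{F}. Suppose it has dimension $h\ge1$. Since $K_{\bar C}$ has no base points, the general member is immersed and the tangent space is $H^0(K_{\bar C})$. The members through $h$ general points are general members with general marked points, so they are regular.

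If all members of such a family passed through a fixed point, or had a branch tangent to a fixed curve, their normal vector fields would vanish at a common point. This is impossible, again because $K_{\bar C}$ has no base points.

Now list the curves in the image of a nonsimple $A$-map, with the rational ones first. These form a nodal curve. Each later curve $C$ passes through its own set of general points. It therefore misses the singular points of the union of its predecessors, and each of its branches is transverse to that union. Finally, along any $\Phi$ the map uses at most one branch of $C$, since two would create a loop in the dual graph. So the map is tame.
\end{proof}

\section{Perturbing the surface}\label{perturb}
Let $U$ satisfy \eqref{F} and let $\Gamma$ be the union of all its $A$-curves, for all $A$. Shrink $U$ to a neighbourhood which retracts onto $\Gamma$. Choose a finite set $B$ of smooth points of $\Gamma$, different from the $p_i$, with many points on each component.

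At each $b\in B$ take local coordinates with $\Omega=dx\wedge dy$ and $\Gamma=\{y=0\}$. Cut $U$ along a small annulus around $b$ in the $x$-coordinate, and reglue by the symplectic map
\begin{equation}\label{reglue}
(x,y)\longmapsto(x,\,y+a_b/x).
\end{equation}
Near $\Gamma\times\{0\}$ this defines a family of symplectic surfaces $(U_a,\Omega_a)$ over a neighbourhood $P$ of $0\in\C^B$. We trivialise it smoothly, fixing the $p_i$. By Stokes' theorem, the period of $\Omega_a$ on the class of a component $C\subset\Gamma$ is $2\pi i\sum_{b\in C}a_b$, up to a universal sign. Let $P_0\subset P$ be the linear subspace on which all these periods vanish. A \emph{perturbation} of $U$ is a surface $U_a$ with $a\in P_0$ sufficiently small.

As $a\to0$, Gromov compactness shows that curves of genus $\le|A|$ and degree $\le D$ through $p_A$ converge to $A$-maps into $\Gamma$. So, after shrinking, the space of $A$-maps to the surfaces $U_a$ is proper over $P$. For fixed $a$ their cycles form a compact analytic set in a small neighbourhood of finitely many points of the cycle space, hence a finite set. Thus $U_a$ again satisfies \eqref{F}, and the construction can be repeated.

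\begin{prop}\label{deform}
Let $f$ be a simple $A$-map with image $C$, and let $\cD_f$ be the germ at $f$ of the space of $A$-maps to the surfaces $U_a$, $a\in P_0$. Then $\cD_f$ is smooth and $\cD_f\to P_0$ is finite and surjective. Its degree is one if and only if $H^0(N_f(-p_A))=0$. The curves over a general $a\in P_0$ are regular.

Moreover, any collection of distinct regular curves with disjoint labels deforms to a nodal curve for general $a\in P_0$.
\end{prop}

\begin{proof}
First let $a$ vary in all of $P$. Only the parameters $a_b$ with $b\in C$ affect a neighbourhood of $C$. A first order deformation of these parameters and of $f$ is a section of $N_f(B-p_A)$, whose polar parts record the $\dot a_b$. Obstructions lie in $H^1(N_f(B-p_A))$, which vanishes since $B\cap C$ is large. As $\chi(N_f(-p_A))=-1$, the deformation space is smooth of dimension $\dim P-1$.

A holomorphic 2-form vanishes on curves, so this space maps to the hyperplane $\sum_{b\in C}a_b=0$. The map is finite by \eqref{F}, hence flat and surjective. The tangent space of its central fibre is $H^0(N_f(-p_A))$. The remaining equations of $P_0$ involve only parameters off $C$, so the first claims follow.

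Since $B\cap C$ is large, sections of $N_f(B-p_A)$ take arbitrary 2-jets at any three points of $\bar C$, and the same holds at nearby points of $\cD_f$. So $df$ vanishes in codimension two in the universal curve, and likewise an unmarked point maps to some $p_i$ in codimension two. Neither happens for general $a$. Since $\cD_f\to P_0$ is generically \'etale, the general curves are regular.

Distinct regular curves deform uniquely and depend on disjoint sets of parameters. By the statement on jets, a tangency imposes three conditions on a pair of points of their normalisations, and a triple point imposes four conditions on a triple. So neither occurs for general $a$.
\end{proof}

New integral curves can appear under perturbation, emerging from reducible or nonreduced ones. The key point is that they never emerge from tame maps.

\begin{prop}\label{rigid}
Let $f_0\colon C_0\to U$ be a tame $A$-map. Any nearby $A$-map to $U_a$, $a\in P_0$, is tame, and its image lies in the union of the deformations of the curves in $f_0(C_0)$. In particular it is nonsimple if $f_0$ is.
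\end{prop}

\begin{proof}
It suffices to treat a family of $A$-maps $f_t\colon C_t\to U_{a(t)}$ over a disc, with total space $\cC$. For each connected component $\Phi$ of a fibre of $f_0$, choose coordinates $x,y$ on $U_{a(t)}$ in which the deformed branches used along $\Phi$ are $\{y=0\}$ or $\{xy=0\}$. Let $\phi_\Phi$ be the pullback of $y$, respectively $xy$, to the germ of $\cC$ along $\Phi$. The proposition follows if all the $\phi_\Phi$ vanish.

Suppose not, and let $t^e$ be the highest power of $t$ dividing them all. Since $C_0$ is reduced, $e\ge1$ and the functions $\psi_\Phi=(\phi_\Phi/t^e)|_{C_0}$ are not all zero.

Let $T$ be a noncontracted component of $C_0$. Contracting $\Omega$ with the normal displacement of $f_t$ at order $t^e$ gives a meromorphic 1-form $\theta$ on $T$. Locally, suppose $T$ maps to the branch $\{y=0\}$, and write $\Omega_{a(t)}=d\alpha$ with $\alpha=ky\,dx$ and $k$ a unit. Then
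$$
\theta=(f_t^*\alpha/t^e)|_T=k\psi_\Phi\,dx\quad\text{or}\quad k\psi_\Phi\,\frac{dx}x\,.
$$
So $\theta$ has at worst simple poles.

We claim its residues vanish. Take a small loop in $T$ around one of its points and transport it to a loop $\ell_t\subset C_t$. Because the dual graph of $C_0$ is a tree, $\ell_t$ bounds a subsurface of $C_t$. Capping the image of this subsurface with a disc in the coordinate ball gives a 2-cycle in $U_{a(t)}$, on which the period of $\Omega_{a(t)}$ is $\pm\int_{\ell_t}f_t^*\alpha$. All periods vanish since $a(t)\in P_0$. Dividing by $t^e$ proves the claim.

So $\theta$ is holomorphic, and is zero if $T$ is rational. If $T$ has positive genus, $\theta$ vanishes at its marked points, because both $f_t$ and the deformed curve pass through the $p_i$. Hence $\theta=0$, by regularity or because $T$ is elliptic. Thus the $\psi_\Phi$ vanish on all noncontracted components. Each is constant on $\Phi$, so they vanish everywhere, a contradiction.
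\end{proof}

Call $U$ \emph{generic} if all its $A$-curves are regular, and every union of such curves with disjoint labels is nodal. (Rational curves have empty label, so any number of them is allowed.)

\begin{thm}\label{generic}
Any $U$ satisfying \eqref{F} becomes generic after finitely many arbitrarily small perturbations. The number of $A$-curves in a given class does not decrease under perturbation.
\end{thm}

\begin{proof}
The second statement is the surjectivity in Proposition \ref{deform}. For the first, suppose inductively that the curves of degree $<k$ satisfy the definition of genericity. Then every nonsimple $A$-map of degree $\le k$ is tame. By Proposition \ref{rigid}, all $A$-curves of degree $\le k$ on a perturbation come from the germs $\cD_f$.

A general perturbation therefore makes all curves of degree $\le k$ regular. It preserves the inductive hypothesis, since the curves of degree $<k$ deform uniquely and the conditions are open. Now choose a new set $B$ and perturb again. By the last part of Proposition \ref{deform}, the curves of degree $\le k$ then satisfy the definition. We stop at $k=D$.
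\end{proof}

\section{Local contributions}
We recall how reduced invariants localise. Let $M$ be a connected component of the space of $A$-maps to $U$. Choose a family of symplectic surfaces $U_s$, over a disc, in which the period on the class of these maps has a simple zero at $s=0$. Then $M$ is also a compact component of the space of $A$-maps to the fibres of the family. That space has virtual dimension zero, and the degree of its virtual class on $M$ is the \emph{contribution} of $M$. For $U=S$ the contributions in the class $\beta$ add up to $\GW_{|A|}(\beta)$; see \cite{BL, KT}.

The contribution does not depend on the family. Indeed \eqref{reglue} can be applied fibrewise to any family, so any two choices are linked through families with more parameters. In these, the discs transverse to the zero locus of the period form a connected set. Deformation invariance also shows that the total contribution of a class is unchanged by perturbation: use the translates by $P_0$ of a line in $P$ on which $\sum_{b\in C}a_b=s\deg C$ for every $C$.

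Here we use virtual classes for analytic targets, as in \cite{Si, Pa}. Below we use Li's degeneration formula \cite{Li} for a neighbourhood of a family of curves. Its construction involves the target only through infinitesimal neighbourhoods of the images of stable maps, which are projective. Projectivity of the target is needed only for properness of the moduli space, and we check this directly. Compare the formal relative invariants of \cite{LLLZ}.

For partitions $\lambda,\mu$ put
$$
E_{\lambda\mu}=\frac1{s_\lambda s_\mu}\sum_\eta s_{\lambda/\eta}\,s_{\mu/\eta}\,.
$$
Up to normalisation this is the coloured HOMFLY invariant of the Hopf link, the link of a node. For classes $\gamma_1,\ldots,\gamma_r$ define
\begin{equation}\label{Z}
Z=\sum_{\lambda_1,\ldots,\lambda_r}\ \prod_v x_v^{|\lambda_v|}\,s_{\lambda_v}^2\,E_{\lambda_v\lambda_v}^{\,\gamma_v^2/2+1}\ \prod_{v<v'}E_{\lambda_v\lambda_{v'}}^{\,\gamma_v\cdot\gamma_{v'}},
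\end{equation}
and let $c(\gamma_\bullet;d_\bullet)$ be the coefficient of $u^{-2}\prod x_v^{d_v}$ in $\log Z$. Only finitely many partitions enter each coefficient. For instance
$$
c(\gamma;1)=1,\qquad c(\gamma_1,\gamma_2;1,1)=\gamma_1\cdot\gamma_2,\qquad c(\gamma;2)=\tfrac18+\big(\tfrac12\gamma^2+1\big).
$$
For the five components of a Kodaira fibre $I_0^*$, with multiplicities $(2,1,1,1,1)$, one finds $c=6$, the Euler characteristic of the fibre.

\begin{thm}\label{local}
Let $U$ be generic. Let $C_v$ be distinct curves whose nonempty labels partition $A$, and let $d_v\ge1$, with $d_v=1$ if $C_v$ has genus $\ge2$. The $A$-maps with cycle $\sum d_vC_v$ contribute
$$
c(\gamma_\bullet;d'_\bullet)\prod_{C_v\text{ of genus }1}\sigma(d_v),
$$
where $(\gamma_v,d'_v)$ is $([C_v],d_v)$ if $C_v$ is rational and $(d_v[C_v],1)$ otherwise.
\end{thm}

\begin{proof}
Shrink $U$ to a neighbourhood of the nodal curve $\Gamma=\bigcup C_v$ containing no other labelled curve.

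\smallskip
$\bullet$ \emph{The degeneration.} We modify the product of $U$ with a disc with coordinate $\tau$. Where $\Gamma=\{y=0\}$ is smooth, take coordinates $(x,w,\tau)$ with $y=\tau^2w$. At a node $\{xy=0\}$ put $x=\tau\xi$, $y=\tau\eta$, $w=\xi\eta$, and use the three charts
$$
(x,\xi^{-1},w),\qquad(\xi,\eta,\tau),\qquad(y,\eta^{-1},w).
$$
The result is a smooth threefold with fibre $U$ over $\tau\ne0$. Its central fibre has normal crossings, no triple points, and two kinds of component.

For each $v$ there is the total space $T_v$ of $\O(\Gamma)|_{\bar C_v}=K_{\bar C_v}(\sum_jx_j)$, where $x_1,\ldots,x_{k_v}$ are the preimages of the nodes. For each node there is a surface $W$, obtained from the $(\xi,\eta)$-plane by adding two curves. The function $w\colon W\to\C$ is a conic bundle whose only singular fibre, over $0$, is a pair of $(-1)$-curves. The two added curves are sections, and they are glued to the fibres of the $T_v$ over the two preimages of the node.

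Introduce a second parameter $s$ by regluing with $w\mapsto w+s/x$ at one point of each $C_v$. For $\tau\ne0$ this is \eqref{reglue} with $a_b=\tau^2s$, so it is a family which computes our contribution.

\smallskip
$\bullet$ \emph{Properness.} We claim that every $A$-map of multidegree $(d_v)$ to an expansion of a fibre has $s=0$ and lies in $\{w=0\}$. This locus is a proper family of curves, so the moduli space is then proper over the $\tau$-disc. For $\tau\ne0$ the claim follows from the period and from \eqref{F}.

Let $\tau=0$. As in Section \ref{curves}, the components dominating the $C_v$ of positive genus use up all the genus, and the dual graph is a tree. On a component which dominates some $\bar C_v$, the coordinate $w$ defines a 1-form with simple poles, vanishing at the markings. On all other components $w$ is constant. A piece of the curve in $W$ with $w\ne0$ has the same degree over both sections, so the residues on its two sides cancel. Adding up all residues leaves $s\sum d_v=0$, so $s=0$.

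Now consider the nodes of the domain at which $w\ne0$. No component contains exactly one of them. This follows from the residue theorem for components dominating a $\bar C_v$, and from stability for contracted components. The remaining components with $w\ne0$ cover smooth conics or fibres of the expansion, and meet a double curve at both ends. Since the graph is a tree, there are no such nodes. So all the 1-forms are holomorphic, and they vanish as in Proposition \ref{rigid}. This proves the claim.

\smallskip
$\bullet$ \emph{The sum over trees.} Li's formula expresses the contribution as a sum over trees. The vertices are connected relative maps to the $T_v$ and $W$, and the edges carry contact orders $n$. Let $\C^*$ scale $w$ and $s$ with weight $\epsilon$, and evaluate each term by localisation \cite{GP}. Restricting to $s=0$ costs a factor $\epsilon^{-1}$, and each edge gives $n\epsilon$. By dimension, a vertex with $\ell$ edges gives $\epsilon^{1-\ell}m$ for a rational number $m$. On a tree the powers of $\epsilon$ cancel. So the contribution is
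\begin{equation}\label{trees}
\sum_{\text{trees}}\frac1{|\mathrm{Aut}|}\prod_{\text{edges}}n\prod_{\text{vertices}}m.
\end{equation}

\smallskip
$\bullet$ \emph{Vertices in $T_v$, for $C_v$ rational.} Consider $\O(j)\oplus\O$ over $\PP^1$ with weights $(1,-1)$, relative to $k$ fibres. Write $(-1)^{h-1}m_h(\mu^1,\ldots,\mu^k)$ for its connected genus $h$ invariants of degree $d$, with $\ell$ unordered contact points in all. For $j=k-2$ the numbers $m_0$ are the ones we want. Put
$$
Z(j,k)=\exp\Big(\sum m_h(\mu^1,\ldots,\mu^k)\,u^{2h-2+\ell}x^d\prod_ip^{(i)}_{\mu^i}\Big).
$$
We need three facts from \cite{BP}. First, with our signs the degeneration formula glues these series by the pairing for which the $s_\lambda(p)$ are orthonormal, adding the degrees $j$. Second, by Mumford's relation $Z(0,k)$ counts covers branched only over the $k$ points, so
$$
Z(0,k)=\sum_\lambda x^{|\lambda|}H_\lambda^{k-2}\prod_is_\lambda(p^{(i)}),\qquad H_\lambda=\frac{u^{|\lambda|}\,|\lambda|!}{\dim\lambda}\,.
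$$
Third, the Calabi--Yau cap is
\begin{equation}\label{cap}
Z(-1,1)=\exp\Big(\sum_n\frac{(-1)^{n-1}x^np_n}{2n\sinh(nu/2)}\Big)=\sum_\lambda x^{|\lambda|}s_{\lambda'}\,s_\lambda(p).
\end{equation}
Gluing the cap to $Z(0,3)$ shows that lowering $j$ by one multiplies the $\lambda$-term by $H_\lambda s_{\lambda'}$. This is invertible, so
\begin{equation}\label{Tv}
Z(k-2,k)=\sum_\lambda x^{|\lambda|}s_{\lambda'}^{2-k}\prod_{i=1}^ks_\lambda(p^{(i)}).
\end{equation}
In degree one this gives $m=1$.

\smallskip
$\bullet$ \emph{Vertices in $W$.} These have genus zero and virtual dimension $\ell-1$. If the degrees over the two sections differ, the moduli space is compact, so $m=0$ unless $\ell=1$. In that case we have a \emph{disc}: a totally ramified $n$-fold cover of a $(-1)$-curve. By \eqref{cap} it has $m=(-1)^{n-1}/n^2$.

If the degrees agree, the moduli space is proper over the $w$-line. The virtual class then pushes forward to zero for dimension reasons unless $\ell=2$. In that case we have a \emph{cylinder}: an $n$-fold cover of a conic, totally ramified over both sections. Looking over a general value of $w$ gives $m=1/n$.

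\smallskip
$\bullet$ \emph{Summation when all $C_v$ are rational.} At each node of $\Gamma$, pair the series \eqref{Tv} with
$$
\exp\Big(\sum_n\frac{(-1)^{n-1}(p_n+p_n')}{2n\sinh(nu/2)}+\sum_n\frac{p_np_n'}n\Big),
$$
whose genus zero terms are the discs and cylinders. The logarithm of the result is a sum over connected graphs, weighted by $u^{2h-2}$ where $h$ is the total genus. Its coefficient of $u^{-2}\prod x_v^{d_v}$ is \eqref{trees}.

By the Cauchy identities, the displayed series pairs with $s_\lambda(p)s_\mu(p')$ to give $\sum_\eta s_{\lambda'/\eta}s_{\mu'/\eta}=s_{\lambda'}s_{\mu'}E_{\lambda'\mu'}$. The curve $C_v$ has $\gamma_v^2/2+1$ nodes and meets $C_{v'}$ in $\gamma_v\cdot\gamma_{v'}$ points. Transposing all partitions, we obtain \eqref{Z}.

\smallskip
$\bullet$ \emph{Curves of positive genus.} Such a $C_v$ carries a single vertex. Its domain $T$ is $\bar C_v$ or, in genus one, one of the $\sigma(d_v)$ pointed \'etale covers of degree $d_v$. All its $\ell$ contact orders are one. Its deformations and obstructions are the cohomology of $K_T$, twisted up by the contact points and down by the markings. This has Euler characteristic $\ell-1$ and weight $\epsilon$. So $m=1$, as for a rational curve of multiplicity one. In a tree, the nodes of $C_v$ itself can only carry discs of weight one, so their number does not matter. This proves the theorem when these $d_v$ are all $1$.

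If $d_v>1$ then $T$ has $d_v$ contact points over each crossing with another curve. We must check that they can be treated as separate crossings. Sum over the discs first, leaving trees whose edges are cylinders. By \eqref{cap} and \eqref{Tv}, a point $x_j$ at which a vertex meets only discs can be deleted without changing its weight. So the weight of a vertex depends only on its degree and on the nonempty profiles of its cylinders. In a tree, each other vertex is joined to $T$ at most once. The trees and their weights are therefore the same as if $C_v$ were replaced by a curve of multiplicity one in the class $d_v[C_v]$.
\end{proof}

\section{Severi degrees}
We now define the numbers $N_g(\beta)$, by induction on the degree of $\beta$. Put
$$
\widehat N_1(\gamma)=\sum_{k|\gamma}\sigma(k)N_1(\gamma/k),\qquad\widehat N_h(\gamma)=N_h(\gamma)\quad\text{for }h\ge2.
$$
Let $\cR$ be a set with $N_0(\gamma)$ elements $R$ of class $\gamma_R=\gamma$, for each effective $\gamma$. The recursion is
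\begin{equation}\label{rec}
\GW_g(\beta)=\sum\ c\big((\gamma_A),(\gamma_R);(1),(d_R)\big)\prod_A\widehat N_{|A|}(\gamma_A).
\end{equation}
The sum is over partitions of $\{1,\ldots,g\}$ into nonempty blocks $A$, effective classes $\gamma_A\ne0$, and multiplicities $d_R\ge0$ for $R\in\cR$, subject to
$$
\sum_A\gamma_A+\sum_Rd_R\gamma_R=\beta.
$$
The left hand side is given by \eqref{GW}. The right hand side is $N_g(\beta)$ plus terms involving only classes of smaller degree.

To state the last part of the theorem, recall that a complex 2-form $\Omega'$ close to $\Omega$ determines an almost complex structure $J'$ close to that of $S$. It is the one for which $\mathrm{Re}\,\Omega'$ and $\mathrm{Im}\,\Omega'$ are anti-invariant, and its curves are the real surfaces on which $\Omega'$ vanishes.

\begin{thm}\label{main}
Let $S$ be any projective $K3$ surface. The recursion \eqref{rec} defines nonnegative integers $N_g(\beta)$, with the following properties.
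\begin{enumerate}
\item $\Sev_g(\beta)\le N_g(\beta)$ for all $g$ and $\beta$.
\item Suppose that the rational components of each nonintegral member of $|\beta|$ form a nodal curve. Then $\Sev_g(\beta)=N_g(\beta)$ for all $g\ge1$. The same holds for $g=0$ if the rational curves in $|\beta|$ are immersed.
\item Equality holds for all $g$ and $\beta$ if and only if every finite union of rational curves on $S$ is nodal.
\item Given $g$ and $D$, there are closed 2-forms $\Omega'$, cohomologous to $\Omega$ and arbitrarily $C^\infty$-close to it, with the following property. Each effective class $\beta$ of degree $\le D$ contains exactly $N_g(\beta)$ irreducible $J'$-holomorphic curves of genus $g$ through $p_1,\ldots,p_g$, and all of them are nodal.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{onS} and Theorem \ref{generic}, we can perturb a neighbourhood of the curves in $S$ to a generic surface $U$. For each $A$, the $A$-maps to $U$ in the class $\beta$ contribute $\GW_{|A|}(\beta)$ in total. Sorting them by their cycles and applying Theorem \ref{local} gives exactly \eqref{rec}, with the numbers of curves on $U$ in place of the $N$'s. By induction on the degree, $U$ contains $N_{|A|}(\beta)$ $A$-curves in the class $\beta$. So the $N_g(\beta)$ are nonnegative integers, and (1) follows from the last statement of Theorem \ref{generic}. The same bound holds on any surface obtained from $S$ by perturbations.

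Under the hypotheses of (2), Proposition \ref{onS} shows that the integral curves in the class $\beta$ are regular and the nonsimple maps are tame. By Propositions \ref{deform} and \ref{rigid}, each perturbation preserves both properties and the number of integral curves. This proves (2), and with it the ``if'' part of (3).

For (4), note that at each perturbation $\Omega_a-\Omega$ is exact on $U$, because $U$ retracts onto $\Gamma$ and $a\in P_0$. It has a primitive which tends to zero with $a$. Cutting this off away from $\Gamma$ extends $\Omega_a$ to a closed form on $S$ in the class of $\Omega$. By Gromov compactness, all $A$-curves of the new almost complex structure lie near $\Gamma$, where it agrees with the complex structure of $U_a$. Doing this at each of the finitely many steps gives $\Omega'$.

It remains to prove the converse in (3). Assume $\Sev_0=N_0$ in all classes, and take $g=0$ and $D$ large. Then no perturbation can increase the number of rational curves. If a rational curve were not immersed, $N_f$ would have torsion, and the curve would split into at least two by Proposition \ref{deform}. So all rational curves are immersed.

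Suppose their union is not nodal. Then there are either two tangent branches, or three pairwise transverse branches through one point. In the first case we can perturb so that the tangency is simple, by the statement on 2-jets in the proof of Proposition \ref{deform}. For each of the two or three branches, take a copy of the normalisation of the curve containing it. Glue these copies as the branches meet in $U$. We obtain a curve $F$ of Kodaira type $III$ or $IV$, lying in a surface $\widetilde U$ which is \'etale over $U$ and deforms along with it.

We have $\O_F(F)\cong\omega_F\cong\O_F$. The parameters $a_b$ map onto the one-dimensional obstruction space $H^1(\O_F)$, through the period of $F$. So the deformations of $F$ form a smooth family of relative dimension one over $P_0$. They make each $\widetilde U_a$ a genus one fibration over a disc. The Euler characteristics of its singular fibres add up to $e(F)$, which is $3$ or $4$.

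For general $a\in P_0$ the components of $F$ deform to a nodal fibre, of type $I_2$ or $I_3$, with Euler characteristic $e(F)-1$. So there is one more singular fibre, an irreducible nodal rational curve. Its normalisation is immersed in $U_a$, and is therefore birational onto its image. This image is close to a nonintegral cycle, so it is a new rational curve. That is a contradiction.
\end{proof}

For the class $2L$ on the double plane of the introduction, the recursion gives
$$
N_0=70956,\qquad N_1=29970,\qquad N_2=6312,\qquad N_3=720.
$$
These count smooth conics through $g$ points which are tangent to the sextic $5-g$ times. The first is Gathmann's number \cite{Ga}. The last two can be checked against de Jonqui\`eres' formula. It gives $720$ for $g=3$, and $6392$ for $g=2$, of which $4\binom63=80$ come from the double line through the two points.

\end{document}
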